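# Transcendence and algebraic independence of crystalline periods of abelian varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a p-adic analogue of Wüstholz's theorem on the periods of abelian varieties, together with an algebraic independence theorem. The periods come from the crystalline–de Rham comparison at a single prime of good reduction. It follows that a homomorphism between reductions lifts, up to isogeny, as soon as its matrix on de Rham cohomology is algebraic. The ramified period of Ancona, Frăţilă and Vezzani is therefore a complete obstruction to descent with good reduction, up to isogeny. We also show that Katz's $E_2$ is transcendental at every ordinary non-CM elliptic curve over $\overline{\mathbb Q}$, and that $\Gamma_p(1/3)$ and $\Gamma_p(1/4)$ are algebraically independent for $p\equiv 11 \pmod{12}$.

## 1. Introduction

Fix a prime $p$, put $C=\overline{\mathbb Q}_p$ with $|p|=1/p$, and regard $\overline{\mathbb Q}$ as a subfield of $C$. Unless stated otherwise, $A$ and $A'$ are abelian varieties over $\overline{\mathbb Q}$ with good reductions $A_0$ and $A'_0$ over $\overline{\mathbb F}_p$. Write $H^1_{\rm cr}$ for crystalline cohomology with coefficients in $C$, and $\operatorname{Hom}^0=\operatorname{Hom}\otimes\mathbb Q$. Berthelot and Ogus [BO] constructed an isomorphism
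$$H^1_{\rm dR}(A/\overline{\mathbb Q})\otimes C\simeq H^1_{\rm cr}(A_0).$$
A homomorphism $A_0\to A'_0$ thus has a matrix with respect to algebraic de Rham bases. Its entries are examples of *André's p-adic periods* [An, AF].

Ancona and Frăţilă formulated a Grothendieck period conjecture for these numbers. As a basic case they ask whether an endomorphism of $A_0$ that preserves the rational structure of de Rham cohomology must lift up to isogeny [AF, Question 3.4]. With Vezzani [AFV], they used the same comparison to define *ramified periods*. These obstruct descent to a smaller number field, and were shown to be nontrivial for certain hyperelliptic curves.

### What was known

The p-adic period conjecture was known for Kummer motives, by the transcendence of p-adic logarithms; see [Anc, Remarque 7.15]. For abelian varieties there was an irrationality statement [AF, Proposition 3.5]: if a non-CM elliptic curve over a quadratic field is supersingular at an inert prime, then some period lies outside that field. The p-adic analytic subgroup theorem [FP] concerns logarithms of algebraic points and does not apply to these periods.

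In November 2026 it was still open whether Katz's p-adic Eisenstein series $E_2$ can even vanish at a non-CM curve over $\overline{\mathbb Q}$ [SB, Question 8.13]. The papers [SB, Mo] answer this conditionally on the period conjecture. Algebraic independence results were available for function field analogues [CWY].

### Main theorems

Let $H(A)$ be the dual of $H^1_{\rm dR}(A/\overline{\mathbb Q})$. For an abelian variety $B$ over $\overline{\mathbb F}_p$, let $\mathbb D(B)$ be the dual of $H^1_{\rm cr}(B)$. An abelian subvariety $B\subset A_0$ gives a subspace $\mathbb D(B)\subset H(A)\otimes C$. We say that $B$ **generates** $A$ if no nonzero homomorphism $A\to A'$ has reduction vanishing on $B$.

**Theorem A.** *If $B\subset A_0$ generates $A$, then the restriction map $H^1_{\rm dR}(A/\overline{\mathbb Q})\to H^1_{\rm cr}(B)$ is injective.*

Consequently, for any $B$ and any pairwise non-isogenous simple $A_i$, the map
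$$\bigoplus_i H^1_{\rm dR}(A_i/\overline{\mathbb Q})\otimes_{\operatorname{End}^0A_i}\operatorname{Hom}^0(B,A_{i,0})\longrightarrow H^1_{\rm cr}(B),\qquad \omega\otimes f\mapsto f^*\omega, \tag{1}$$
is injective. So all $\overline{\mathbb Q}$-linear relations among the vectors $f^*\omega$ come from bilinearity and functoriality. Wüstholz's theorem on complex abelian periods [Wü] is the same statement with a circle in place of $B$.

**Theorem B.** *Suppose that $B\subset A_0$ generates $A$ and that $\dim A>2\dim B$. Then every field of definition of the subspace $\mathbb D(B)\subset H(A)\otimes C$ has transcendence degree at least $2$.*

### Consequences

**Corollary 1 (lifting).** *If $f\in\operatorname{Hom}^0(A_0,A'_0)$ maps $H^1_{\rm dR}(A'/\overline{\mathbb Q})$ into $H^1_{\rm dR}(A/\overline{\mathbb Q})$, then $f$ is the reduction of an element of $\operatorname{Hom}^0(A,A')$.*

This answers [AF, Question 3.4]. Applied to symmetric homomorphisms $A_0\to A_0^\vee$, it proves the weak p-adic period conjecture [AF, Question 3.1] for divisor classes on abelian varieties.

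Now let $L/K$ be an extension of number fields and $\mathfrak p$ a prime of $L$. Let $\hat L/\hat K$ be the completed extension, and $\hat L_0$ its maximal unramified subextension. For $A/L$ with good reduction at $\mathfrak p$, the ramified period of $H^1(A)$ is *trivial* if some $L$-basis of $H^1_{\rm dR}(A/L)$ is a basis of the crystalline cohomology with coefficients in $\hat L_0$ [AFV, §3].

**Corollary 2 (descent).** *The ramified period of $H^1(A)$ is trivial if and only if $A$ is $L$-isogenous to the base change of an abelian variety over $L_0=L\cap\hat L_0$ with good reduction at the prime below $\mathfrak p$.*

When $L/K$ is totally ramified at $\mathfrak p$, we have $L_0=K$.

**Corollary 3.** *Let $E/\overline{\mathbb Q}$ be a non-CM elliptic curve with good ordinary reduction, and let $\omega\ne0$ be an invariant differential over $\overline{\mathbb Q}$. Then Katz's value $E_2(E,\omega)$ is transcendental.*

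For CM curves this value is algebraic [Ka1].

Let $\mathcal P(A)$ be the field generated over $\overline{\mathbb Q}$ by the matrix entries of all endomorphisms of $A_0$, in a basis of $H^1_{\rm dR}(A/\overline{\mathbb Q})$.

**Corollary 4.** *Suppose that $A\neq0$ and $A_0$ is supersingular. If $A$ is isogenous to a power of a CM elliptic curve, then $\operatorname{trdeg}\mathcal P(A)=1$. Otherwise $\operatorname{trdeg}\mathcal P(A)\ge2$, with equality if $A$ is a CM surface.*

This is the transcendence degree predicted by the strong p-adic period conjecture of [AF] for all CM elliptic curves and CM abelian surfaces with supersingular reduction.

Let $\Gamma_p$ be Morita's gamma function, put $B_p(r,s)=\Gamma_p(r)\Gamma_p(s)/\Gamma_p(r+s)$, and write $\langle\cdot\rangle$ for the fractional part.

**Corollary 5.** *Let $p$ be odd.*

1. *Let $p\nmid d$ and $r,s\in\frac1d\mathbb Z$, with $r,s,r+s\notin\mathbb Z$. Put $\Xi=\{u\in(\mathbb Z/d)^\times:\langle ur\rangle+\langle us\rangle<1\}$. If $p\,\Xi\ne\Xi$, then $B_p(r,s)$ is transcendental.*
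2. *$\Gamma_p(1/3)$ is transcendental if $p\equiv2\pmod3$, and $\Gamma_p(1/4)$ is transcendental if $p\equiv3\pmod4$.*
3. *$\Gamma_p(1/3)$ and $\Gamma_p(1/4)$ are algebraically independent if $p\equiv11\pmod{12}$.*
4. *$\Gamma_p(1/5)$ and $\Gamma_p(2/5)$ are algebraically independent if $p\not\equiv0,1\pmod5$.*

The congruences in (2)–(4) cannot be relaxed, since $\Gamma_p(j/d)$ is algebraic when $p\equiv1\pmod d$ [GK].

We do not prove the strong conjecture for non-CM elliptic curves. It predicts transcendence degree 2 in the ordinary case and 3 in the supersingular case. We obtain the lower bounds 1 and 2.

**Remark on ramified primes.** Our theorems have no ramification hypothesis. In [AF, §7] such a hypothesis is motivated by an example, attributed to André, of a CM elliptic curve $E$ with $p$ ramified in the CM field, all of whose periods are said to be algebraic. Read as a statement about all of $\operatorname{End}(E_0)$, this is incompatible with Corollary 4.

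The *Frobenius* matrix is indeed algebraic in that situation. If $E$ has CM by the maximal order and $(p)=\mathfrak p^2$, then $E\to E/E[\mathfrak p]$ has degree $p$, so it reduces to Frobenius followed by an isomorphism. But this gives no information on the endomorphisms of $E_0$ that do not commute with the complex multiplication. I believe this explains the discrepancy.

### Method

The p-adic exponential has a finite radius of convergence and no periods, so the complex proofs do not transfer. We use two facts about the universal vector extension $A^\natural$ instead.

First, it is a crystal. Hence $\mathbb D(B)$ is tangent to a homomorphism into $A^\natural$ defined on the whole p-adic completion of a lift of $B^\natural$.

Second, in characteristic $p$ the group $B^\natural$ contains an abelian variety of half its dimension, and this subvariety carries all the prime-to-$p$ torsion. Line bundles have few sections on its infinitesimal neighbourhoods. An auxiliary polynomial can therefore be made very small at very many torsion points (Proposition 3.2).

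The rest is Gelfond's method with Philippon's zero estimate. Making an auxiliary function small, rather than zero, by the box principle is an idea of Waldschmidt [Wa]. Counting sections on infinitesimal neighbourhoods is familiar from algebraization theorems such as Bost's [Bo].

## 2. The main inequality

Both theorems follow from one statement.

**Theorem 2.1.** *Let $a=\dim A$, and let $B\subset A_0$ be an abelian subvariety of dimension $g\ge1$. Let $W\subset H(A)\otimes C$ be a subspace of dimension $w<2a$ containing $\mathbb D(B)$. Put $\mu=w/2a$, and assume:*

> (S) *For every quotient $A\to\bar A$, the image of $W$ in $H(\bar A)\otimes C$ has dimension at least $2\mu\dim\bar A$.*

*If $W$ is defined over a field $\Omega$, with $\overline{\mathbb Q}\subset\Omega\subset C$, of transcendence degree $t\in\{0,1\}$, then*
$$t\,(w-g)\ \ge\ 2g\,(1-\mu).$$

*Proof of Theorems A and B.* If Theorem A fails, then $\mathbb D(B)$ lies in a hyperplane $W$ defined over $\overline{\mathbb Q}$. If Theorem B fails, take $W=\mathbb D(B)$.

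In either case choose a nonzero quotient $\bar A$ minimizing $\dim\bar W/\dim\bar A$, where $\bar W$ is the image of $W$. Replace $A,W,B$ by their images. Then (S) holds and $\mu$ has not increased. Also $g\geq1$, because $B$ generated $A$.

In the first case $t=0$ and $\mu<1$, which contradicts Theorem 2.1. In the second case $t\le1$, $w=2g$ and $\mu<1/2$. Theorem 2.1 then gives $g\ge2g(1-\mu)>g$, a contradiction. ∎

Sections 3–5 prove Theorem 2.1. Let $G=A^\natural$ be the universal vector extension of $A$. It is an extension of $A$ by a vector group of dimension $a$, and $\operatorname{Lie}G=H^1_{\rm dR}(A^\vee)=H(A)$ [MM, Chapter I].

## 3. Counting sections

Let $F\subset C$ be a finite extension of $\mathbb Q_p$, with ring of integers $\mathcal O$, uniformizer $\pi$ and residue field $k$. Take $F$ large enough that $A$ comes from an abelian scheme $\mathcal A/\mathcal O$, the subvariety $B$ is defined over $k$, and $W$ is defined over $F$. Put $\mathcal G=\mathcal A^\natural$. For $p\nmid N$, the group scheme $\mathcal G[N]\simeq\mathcal A[N]$ is finite étale of order $N^{2a}$.

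A hat denotes p-adic completion, not completion at the origin. For example, $\hat{\mathbb G}_a=\operatorname{Spf}\mathcal O\langle z\rangle$. If $\mathcal H$ is a smooth commutative p-adic formal group scheme and $u\in p^2\operatorname{Lie}\mathcal H$, then $z\mapsto\exp(zu)$ is a homomorphism $\hat{\mathbb G}_a\to\mathcal H$ that is trivial modulo $\pi$. This holds because the numbers $p^{2j}/j!$, for $j\geq1$, are divisible by $p$ and tend to $0$.

**Lemma 3.1.** *There exist a smooth commutative p-adic formal group scheme $\mathcal H/\mathcal O$ of relative dimension $w$, a homomorphism $\Psi:\mathcal H\to\hat{\mathcal G}$, and an abelian subvariety $Z\subset\mathcal H_k$ of dimension $g$, such that:*

1. *$d\Psi$ maps $\operatorname{Lie}\mathcal H\otimes C$ isomorphically onto $W$.*
2. *The induced map $\psi:Z\to\mathcal A_k$ has finite kernel of $p$-power order.*
3. *For $p\nmid N$, the group $\mathcal H[N]$ is finite étale with special fibre $Z[N]$.*

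*Proof.* Deformations of abelian varieties are unobstructed, so $B$ lifts to a formal abelian scheme $\mathcal B/\mathcal O$. By Drinfeld's rigidity lemma [Ka2, Lemma 1.1.3], for some $m$ the inclusion $B\to\mathcal A_k$, multiplied by $p^m$, lifts to a homomorphism $f$ over $\mathcal O/p^2$.

The ideal $(p^2)$ has topologically nilpotent divided powers. By the crystalline nature of the universal extension [MM, Chapter II, §1], $f^\natural$ lifts to a homomorphism of p-adic formal group schemes
$$\Phi:\mathcal B^\natural\to\hat{\mathcal G}$$
whose differential is the map induced by $f$ on crystalline homology.

We recall the construction. The group $\mathcal B^\natural$ classifies rigidified line bundles in $\operatorname{Pic}^0(\mathcal B^\vee)$ equipped with an integrable connection $\nabla$. Lift $f^\vee$ locally to morphisms of formal schemes. The pullbacks under two local lifts are identified by Taylor's formula $\sum_\alpha\delta^\alpha\nabla^\alpha/\alpha!$, where $\delta$ is the difference of the lifts in local coordinates. This converges because $\delta\equiv0\pmod{p^2}$. So the pullbacks glue, and this defines $\Phi$. On Lie algebras, the same formula defines the crystalline pullback on $H^1_{\rm dR}$.

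The Berthelot–Ogus isomorphism is functorial for morphisms modulo $p$ [BO, §2]. Hence $d\Phi\otimes C$ is injective with image $\mathbb D(B)$. Choose $e_1,\dots,e_{w-2g}\in p^2\operatorname{Lie}\mathcal G$ spanning a complement of $\mathbb D(B)$ in $W$, and set
$$\mathcal H=\mathcal B^\natural\times\hat{\mathbb G}_a^{\,w-2g},\qquad \Psi(b,z)=\Phi(b)+\exp\Big(\sum z_je_j\Big).$$
This gives (1).

The special fibre $\mathcal H_k$ is an extension of $B$ by a vector group, and $p$ kills that vector group. So multiplication by $p$ on $\mathcal H_k$ factors through a homomorphism $B\to\mathcal H_k$. Let $Z$ be its image. The composite $B\to Z\to\mathcal A_k$ is $p^{m+1}$ times the inclusion. This gives $\dim Z=g$ and (2).

Finally, $\mathcal H[N]\simeq\mathcal B[N]$ is étale of order $N^{2g}$, which is also the order of $Z[N]$. This gives (3). ∎

Take any $F$-rational basis $v_1,\dots,v_w$ of $W$. After multiplying it by a power of $p$, we may assume that $v_j=d\Psi(u_j)$ with $u_j\in p^2\operatorname{Lie}\mathcal H$.

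For $p\nmid N$, a point $x\in G[N]$ is a point of $\mathcal G$ over a finite unramified extension $\mathcal O'$ of $\mathcal O$. Define
$$\epsilon_x:\operatorname{Spf}\mathcal O'\langle z_1,\dots,z_w\rangle\to\hat{\mathcal G},\qquad z\mapsto x+\exp\Big(\sum z_jv_j\Big).$$
Let $\mathcal L$ be the pullback to $\mathcal G$ of a relatively ample line bundle $\Lambda$ on $\mathcal A$.

**Proposition 3.2.** *There is a constant $c$ with the following property. For all $D,n,N\ge1$ with $p\nmid N$, the subgroup*
$$\{s\in H^0(\mathcal G,\mathcal L^D):\ \epsilon_x^*s\equiv0\!\!\pmod{\pi^n}\ \text{ for all }x\in G[N]\}$$
*has index at most $\exp\big(c\,N^{2a-2g}D^g\,n^{w-g+1}\big)$.*

*Proof.* Let $\mathcal I\subset\mathcal O_{\mathcal H}$ be the ideal of $Z$, which contains $\pi$. Let $Z_n$ be the scheme defined by $\mathcal I^n$. Let $\rho$ be the pullback map on sections of $\mathcal L^D$ along
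$$\mathcal G[N]\times Z_n\to\mathcal G,\qquad(x,h)\mapsto x+\Psi(h).$$
The map $z\mapsto\exp(\sum z_ju_j)$ is trivial modulo $\pi$, so it pulls $\mathcal I$ back into $(\pi)$. The subgroup in the statement therefore contains $\ker\rho$. It suffices to bound the length of the $\mathcal O$-module $\operatorname{im}\rho$.

This length is unchanged by a finite unramified extension of $\mathcal O$. To compute it, we may thus assume that $\mathcal G[N]$ and $\mathcal H[N]$ are constant. Then $\rho=(\rho_x)_{x\in G[N]}$, where $\rho_x$ takes values in $H^0(Z_n,\mathcal M_x)$ and $\mathcal M_x=(x+\Psi)^*\mathcal L^D$.

By Lemma 3.1(3), translation by $\mathcal H[N]$ preserves $\mathcal I$. So $\ker\rho_x$ depends only on the class of $x$ modulo $\Psi(\mathcal H[N])$. By Lemma 3.1(2), there are $N^{2a-2g}$ classes. It remains to show that
$$\operatorname{length}H^0(Z_n,\mathcal M_x)\le\chi(Z,\psi^*\Lambda)\,D^g\,n^{w-g+1}. \tag{2}$$

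Since $Z$ is a smooth subgroup of the smooth group $\mathcal H_k$, its conormal bundle in $\mathcal H_k$ is trivial of rank $w-g$. Hence $\mathcal I$ is locally generated by a regular sequence, and there is an exact sequence
$$0\to\mathcal O_Z\xrightarrow{\ \pi\ }\mathcal I/\mathcal I^2\to\mathcal O_Z^{\,w-g}\to0.$$
Therefore $\mathcal I^j/\mathcal I^{j+1}=\operatorname{Sym}^j(\mathcal I/\mathcal I^2)$ is an iterated extension of $\binom{j+w-g}{w-g}\le(j+1)^{w-g}$ copies of $\mathcal O_Z$. So $\mathcal M_x|_{Z_n}$ is an iterated extension of at most $n^{w-g+1}$ copies of $\mathcal M_x|_Z$.

The bundle $\mathcal M_x|_Z$ is algebraically equivalent to the ample bundle $\psi^*\Lambda^D$. By Riemann–Roch on the abelian variety $Z$, its space of sections has dimension $D^g\chi(Z,\psi^*\Lambda)$. This proves (2). ∎

## 4. Three Diophantine tools

For a multi-index $\tau\in\mathbb N^w$, write $v^\tau=v_1^{\tau_1}\cdots v_w^{\tau_w}$. This is an invariant differential operator on $G_C$ of order $|\tau|$.

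**Lemma 4.1 (zero estimate).** *Assume* (S), *and fix a locally closed embedding $G\subset\mathbb P^r$. There is a constant $c_0$ with the following property. Let $N\ge c_0D^{1-\mu}$, and let $P$ be a form of degree $D$ over $C$ that does not vanish identically on $G$. Then*
$$v^\tau(P/X_i^D)(x)\ne0$$
*for some $x\in G[N]$, some $i$ with $X_i(x)\neq0$, and some $\tau$ with $|\tau|\le2aD$.*

*Proof.* Suppose not. Then $P$ vanishes to order greater than $D\dim G$ along $W$ on the finite group $G[N]$. By Philippon's zero estimate [Ph, Théorème 2.1], there is a connected algebraic subgroup $G'\ne G_C$ with
$$D^{\dim W-\dim(W\cap\operatorname{Lie}G')}\cdot\#\big((G[N]+G')/G'\big)\le c\,D^{2a-\dim G'},$$
where $c$ depends only on the embedded group $G$.

Let $A'$ be the image of $G'$ in $A_C$. It is defined over $\overline{\mathbb Q}$, as is every abelian subvariety. The group $G'$ is a vector extension of $A'$, so it receives a homomorphism from $A'^\natural$ over $A'$. By uniqueness in the universal property, the composite $A'^\natural\to G$ is the functorial map. Thus $\operatorname{Lie}G'\supset H(A')$. In particular $\bar a=\dim A/A'$ is at least $1$.

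The image of $G[N]$ in $G/G'$ has at least $N^{2\bar a}$ elements. Using (S) for the quotient $A/A'$, we obtain
$$N^{2\bar a}\le c\,D^{\operatorname{codim}(W+\operatorname{Lie}G')}\le c\,D^{2\bar a(1-\mu)}.$$
This is false if $c_0>\max(1,c)$. ∎

The next lemma lets us descend from the field of $N$-torsion points by a trace. A norm would multiply degrees and heights by the degree of that field, which is too costly when $t=1$.

**Lemma 4.2.** *Let $M$ be a number field of degree $d$ and root discriminant $\delta$. Let $\xi_1,\dots,\xi_m\in M$, and let $h$ be the absolute logarithmic Weil height of $(1:\xi_1:\dots:\xi_m)$. Then $M$ has a $\mathbb Q$-basis of elements $\lambda$ such that $\lambda$ and all the $\lambda\xi_i$ are algebraic integers whose complex conjugates have modulus at most $\sqrt d\,\delta e^h$.*

*Proof.* Put $\mathfrak a=\{\lambda\in\mathcal O_M:\lambda\xi_i\in\mathcal O_M\text{ for all }i\}$. For $\sigma:M\to\mathbb C$, put $r_\sigma=\max_i(1,|\sigma\xi_i|_\infty)$. Then $\mathrm N\mathfrak a\cdot\prod_\sigma r_\sigma=e^{dh}$.

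Give $\mathfrak a$ the Euclidean norm $\|\lambda\|^2=\sum r_\sigma^2|\sigma\lambda|_\infty^2$. The dual lattice is isometric to $\mathfrak a^{-1}\mathfrak d^{-1}$ with squared norm $\sum r_\sigma^{-2}|\sigma\nu|_\infty^2$, where $\mathfrak d$ is the different. By the inequality of arithmetic and geometric means, its nonzero vectors have length at least $\sqrt d/(\delta e^h)$.

By the transference theorem [Ba, Theorem 2.1], the last minimum of a lattice of rank $d$ times the first minimum of its dual is at most $d$. So $\mathfrak a$ contains $d$ independent vectors of length at most $\sqrt d\,\delta e^h$. ∎

The last tool combines Liouville's inequality with the p-adic form of Gelfond's criterion.

**Lemma 4.3.** *Let $y\in C^m$ with $t=\operatorname{trdeg}\mathbb Q(y)\le1$. Suppose that for every large integer $D$ there is $Q_D\in\mathbb Z[Y_1,\dots,Y_m]$, of degree and logarithmic height $O(D\log D)$, with*
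$$0<|Q_D(y)|\le\exp(-D^\kappa).$$
*Then $\kappa\le1+t$.*

*Proof.* Suppose that $\kappa>1+t$. If $t=1$, choose a transcendental $\theta\in\mathbb Q(y)$ with $|\theta|\le1$. If $t=0$, put $\theta=1$.

In a basis of $\mathbb Q(y)$ over $\mathbb Q(\theta)$, the matrices of multiplication by the $y_i$ have a common denominator $q\in\mathbb Z[\theta]$. Compute the norm of $q^{\deg Q_D}Q_D(y)$ as a determinant. It equals $R_D(\theta)$, where $R_D\in\mathbb Z[X]$ has degree and logarithmic height $O(D\log D)$. The other conjugates of $Q_D(y)$ are values of $Q_D$ at fixed points of $C^m$. Hence
$$0<|R_D(\theta)|\le\exp\big(-D^\kappa+O(D\log D)\big).$$
If $t=0$, then $R_D(\theta)$ is a nonzero integer of size $\exp(O(D\log D))$, and this is impossible.

Let $t=1$. For nonzero $R\in\mathbb Z[X]$ put $s(R)=\deg R+\log\mathrm M(R)$, where $\mathrm M$ is the Mahler measure. This function is additive on products. For a suitable $S_D=cD\log D$ and large $D$, we have $s(R_D)\le S_D$ and $|R_D(\theta)|\le\exp(-3S_D^2)$. So some irreducible factor $f_D\in\mathbb Z[X]$ of $R_D$, necessarily nonconstant, satisfies
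$$|f_D(\theta)|\le\exp(-3S_D\,s(f_D)).$$

Put $s=s(f_D)$ and $s'=s(f_{D+1})$. The resultant of $f_D$ and $f_{D+1}$ is an integer of modulus at most $e^{ss'}$. It lies in the ideal of $\mathbb Z[X]$ that they generate, so its p-adic absolute value is at most
$$\exp(-3S_D\min(s,s'))<e^{-ss'}.$$
It therefore vanishes, and $f_{D+1}=\pm f_D$ for all large $D$. Since $f_D(\theta)\to0$, we get $f_D(\theta)=0$. This contradicts the transcendence of $\theta$. ∎

## 5. Proof of Theorem 2.1

Suppose that $t(w-g)<2g(1-\mu)$. Then we can fix $\kappa$ with
$$1+t<\kappa<1+\frac{t+2g(1-\mu)}{w-g+1}. \tag{3}$$
We will construct polynomials contradicting Lemma 4.3. Implied constants are independent of the large integer $D$.

### Step 0. Preparations

Let $K\subset\overline{\mathbb Q}$ be a number field over which $A$ is defined and has good reduction at the place induced by $C$. Let $\partial_1,\dots,\partial_{2a}$ be a $K$-basis of $\operatorname{Lie}G$. Choose a basis $v_j=\sum_iy_{ji}\partial_i$ of $W$ with $y_{ji}\in\Omega$. If $t=1$, choose a transcendental $\theta\in\Omega$ with $|\theta|\le1$. If $t=0$, put $\theta=1$.

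Take the field $F$ of §3 to contain $K$, $\theta$ and the $y_{ji}$, and scale the $v_j$ as in §3. Let $y$ be the tuple consisting of $\theta$, the $y_{ji}$, and a $\mathbb Z$-basis of $\mathcal O_K$. Then $\operatorname{trdeg}\mathbb Q(y)=t$.

We use Serre's compactification $q:\bar G\to A$ over $K$, with fibres $(\mathbb P^1)^a$ and boundary divisor $G_\infty$ [Se, §1]. It has the following properties.

* The translation action of $G$ extends to $\bar G$.
* Multiplication by any integer $\ell\geq1$ extends to $\bar G$. Since the linear part of $G$ is a vector group, $[\ell]^*G_\infty=G_\infty$.
* If $\Lambda$ is a sufficiently high power of a symmetric ample bundle on $A$, then $q^*\Lambda(G_\infty)$ is very ample.

We may assume that $\Lambda$ extends to a relatively ample, globally generated bundle on the abelian scheme. Choose $K$-rational sections $X_0,\dots,X_r$ that span $H^0(\bar G,q^*\Lambda(G_\infty))$, extend to sections of $\mathcal L$ on $\mathcal G$, and generate $\mathcal L$ there. To do so, scale any spanning set and adjoin integral generators of $\Lambda$. These sections embed $\bar G$ in $\mathbb P^r$.

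Fix a prime $\ell\ne p$. Let $N$ be the least power of $\ell$ with $N\ge c_0D^{1-\mu}$. We need two estimates on the $N$-torsion.

First, the Weil height in $\mathbb P^r$ satisfies
$$h(x)=O(\log D)\qquad(x\in G[N]). \tag{4}$$
Indeed, $h=h_\Lambda\circ q+h_{G_\infty}+O(1)$. The first term is bounded on torsion points. The second satisfies $h_{G_\infty}(\ell x)=h_{G_\infty}(x)+O(1)$, so it is $O(\log N)$ on $G[N]$.

Second, the field $K_N=K(G[N])=K(A[N])$ is Galois over $K$, of degree at most $N^{4a^2}$. It is unramified outside a fixed finite set of primes. By Hensel's bound $v_{\mathfrak P}(\mathfrak d)\le e-1+v_{\mathfrak P}(e)$, each ramified rational prime $\ell'$ contributes at most $\log\ell'+\log[K_N:\mathbb Q]$ to the logarithm of the root discriminant $\delta_N$. Hence
$$\log[K_N:\mathbb Q]+\log\delta_N=O(\log D). \tag{5}$$

### Step 1. The auxiliary form

Let $n$ be the least integer with $|\pi|^n\le\exp(-D^\kappa)$. Choose monomials $M_1,\dots,M_\nu$ of degree $D$ in the $X_i$ that are linearly independent on $G$, with $\nu\gg D^{2a}$. Consider the forms
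$$P=\sum_{j=1}^\nu\ \sum_{0\le e<D^t}b_{je}\,\theta^eM_j,\qquad b_{je}\in\mathbb Z,\quad0\le b_{je}<2^D.$$
They define sections of $\mathcal L^D$ on $\mathcal G$. These sections are pairwise distinct, and the logarithm of their number is $\gg D^{2a+1+t}$.

The logarithm of the index in Proposition 3.2 is $O(D^\beta)$, where
$$\beta=(2a-2g)(1-\mu)+g+\kappa(w-g+1).$$
Since $2a(1-\mu)=2a-w$, the upper bound in (3) says exactly that $\beta<2a+1+t$.

For large $D$, two of our sections therefore lie in the same coset. Their difference is a form $P$ of the same shape, with integers $b_{je}$ of modulus less than $2^D$. It does not vanish identically on $G$, and
$$\epsilon_x^*P\equiv0\pmod{\pi^n}\qquad\text{for all }x\in G[N]. \tag{6}$$

### Step 2. A nonzero derivative

Among all triples $(\tau,x,i)$ with $x\in G[N]$, $X_i(x)\ne0$ and $v^\tau(P/X_i^D)(x)\ne0$, choose one with $|\tau|$ minimal. By Lemma 4.1, $|\tau|\le2aD$.

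Put $x_j=(X_j/X_i)(x)\in K_N$. For $\sigma\in\operatorname{Gal}(K_N/K)$, put
$$\xi_\sigma=v^\tau(P/X_i^D)(\sigma x).$$
Here $\sigma$ acts only on the point, not on $P$ or on the $v_j$. We have $\xi_1\ne0$.

Given $\sigma$, choose $j$ such that $X_j$ generates $\mathcal L$ at the integral point $\sigma x$. Then $X_j$ generates $\epsilon_{\sigma x}^*\mathcal L$, because $\epsilon_{\sigma x}$ is constant modulo $\pi$. So (6) gives $|v^\tau(P/X_j^D)(\sigma x)|\le|\pi|^n$.

By minimality of $|\tau|$, all derivatives of lower order vanish at $\sigma x$. Leibniz's rule then gives $\xi_\sigma=(\sigma x_j)^D\,v^\tau(P/X_j^D)(\sigma x)$. Thus
$$|\xi_\sigma|\le|\pi|^n\max_j|\sigma x_j|^D. \tag{7}$$

### Step 3. Taking a trace

The invariant vector fields extend to $\bar G$. So each $\partial_l(X_j/X_i)$ is regular on the affine variety $\bar G\cap\{X_i\ne0\}$, and is a fixed polynomial over $K$ in $X_0/X_i,\dots,X_r/X_i$. Let $b\geq1$ be a common denominator of all these polynomials. By induction on $|\tau|$,
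$$b^{|\tau|}\,v^\tau(P/X_i^D)=R(y;X_0/X_i,\dots,X_r/X_i)$$
for a polynomial $R(Y;U)$ over $\mathcal O_K$.

Each of the $O(D)$ differentiations raises the degree by $O(1)$. At each complex place, it multiplies the sum of the moduli of the coefficients by $O(D)$. So $R$ has degree at most some $m=O(D)$, which we take to be at least $D$. The conjugates of its coefficients have modulus at most $\exp(O(D\log D))$.

Apply Lemma 4.2 to $K_N$ and to all monomials of degree at most $m$ in $x_0,\dots,x_r$. The relevant height is $m\,h(x)$. By (4) and (5), we obtain a $\mathbb Q$-basis of $K_N$ consisting of elements $\lambda$ with this property: the product of $\lambda$ with any of these monomials is an algebraic integer whose conjugates have modulus at most $\exp(O(D\log D))$.

The embeddings $\sigma:K_N\to C$ are linearly independent over $C$, and $\xi_1\ne0$. So some $\lambda$ in this basis satisfies $\sum_\sigma\sigma(\lambda)\xi_\sigma\ne0$. Put
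$$Q(Y)=\operatorname{Tr}_{K_N/K}\big(\lambda\,R(Y;x_0,\dots,x_r)\big)\in\mathcal O_K[Y],$$
where the trace is taken on coefficients. Then
$$Q(y)=b^{|\tau|}\sum_\sigma\sigma(\lambda)\,\xi_\sigma\ne0.$$
The numbers $\lambda x_j^D$ are algebraic integers, so (7) gives
$$|Q(y)|\le|\pi|^n\le\exp(-D^\kappa).$$

The polynomial $Q$ has degree $O(D)$, and the conjugates of its coefficients have modulus at most $\exp(O(D\log D))$. Expand these coefficients in the $\mathbb Z$-basis of $\mathcal O_K$, which is part of $y$. This gives $Q_D\in\mathbb Z[Y]$, of degree $O(D)$ and logarithmic height $O(D\log D)$, with $Q_D(y)=Q(y)$.

Such a polynomial exists for every large $D$. Lemma 4.3 gives $\kappa\le1+t$, contradicting (3). This proves Theorem 2.1, and with it Theorems A and B. ∎

## 6. Proofs of the corollaries

We work up to isogeny. Let $f:B\to A_0$ be a homomorphism. Since $\operatorname{End}^0A$ is semisimple, the left ideal $\{u\in\operatorname{End}^0A:uf=0\}$ is generated by an idempotent $1-e$. Then $f$ factors through the reduction of $A_f:=eA$, and its image generates $A_f$. So Theorem A gives, for $\omega\in H^1_{\rm dR}(A/\overline{\mathbb Q})$,
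$$f^*\omega=0\quad\Longrightarrow\quad\omega|_{A_f}=0. \tag{8}$$

**Injectivity of (1).** For each $i$, choose a basis of $\operatorname{Hom}^0(B,A_{i,0})$ over the division algebra $\operatorname{End}^0A_i$, say with $n_i$ elements. These bases define a map $f$ from $B$ to the reduction of $A=\prod A_i^{n_i}$. Their linear independence says that $A_f=A$. The map (1) is identified with $f^*$ on $H^1_{\rm dR}(A/\overline{\mathbb Q})$, which is injective by (8). ∎

### Corollary 1

We prove a stronger statement.

**Proposition 6.1.** *For every $f\in\operatorname{Hom}(A_0,A'_0)\otimes\overline{\mathbb Q}$ there is $u\in\operatorname{Hom}(A,A')\otimes\overline{\mathbb Q}$ such that $f^*\omega=u^*\omega$ whenever both $\omega$ and $f^*\omega$ are de Rham classes over $\overline{\mathbb Q}$. If $f$ has rational coefficients, so does $u$.*

*Proof.* Write $f=\sum_{j=1}^mc_jf_j$, with $f_j$ homomorphisms. Consider
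$$\varphi=(1,f_1,\dots,f_m):A_0\to(A\times A'^m)_0.$$
The subvariety $(A\times A'^m)_\varphi$ surjects onto $A$, since its reduction surjects onto $A_0$. So it has a section $(1,u_1,\dots,u_m)$ up to isogeny.

If $\omega$ and $\eta=f^*\omega$ are defined over $\overline{\mathbb Q}$, then $\varphi^*$ kills the class $(-\eta,c_1\omega,\dots,c_m\omega)$. By (8), this class vanishes on the section. Hence $\eta=\sum c_ju_j^*\omega$, and we take $u=\sum c_ju_j$. ∎

Corollary 1 follows because $H^1_{\rm cr}$ is faithful on $\operatorname{Hom}^0$. ∎

### Corollary 2

If $A$ is $L$-isogenous to $A'_L$, with $A'/L_0$ of good reduction, then any basis of $H^1_{\rm dR}(A'/L_0)$ shows that the period is trivial. This direction is the observation of [AFV].

Conversely, embed $\hat L$ in $C$, and let $\mathbf e$ be a basis showing that the period is trivial. Let $\mathcal S$ be the set of $\gamma\in\operatorname{Gal}(\overline{\mathbb Q}/K)$ for which there is a quasi-isogeny $u_\gamma:A\to A^\gamma$ over $\overline{\mathbb Q}$ with $u_\gamma^*\mathbf e^\gamma=\mathbf e$.

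Such a $u_\gamma$ is unique and depends only on $\gamma|_L$. The set $\mathcal S$ is a subgroup, with $u_{\gamma\gamma'}=\gamma(u_{\gamma'})u_\gamma$. It contains $\operatorname{Gal}(\overline{\mathbb Q}/L)$, so it is open.

Let $\gamma\in\operatorname{Gal}(C/\hat L_0)$. It acts trivially on the residue field of $\hat L$, so $A$ and $A^\gamma$ have the same special fibre. The comparison isomorphism is compatible with base change, and $\mathbf e$ is a crystalline basis over $\hat L_0$. Hence the identity of the special fibre carries $\mathbf e^\gamma$ to $\mathbf e$. By Corollary 1 it lifts. So $\gamma\in\mathcal S$, and $u_\gamma$ reduces to the identity.

The fixed field of $\mathcal S$ therefore lies in $L\cap\hat L_0$, so $\mathcal S\supset\operatorname{Gal}(\overline{\mathbb Q}/L_0)$. Let $\sigma$ run over the $L_0$-embeddings of $L$ in $\overline{\mathbb Q}$. By the cocycle relation, the image of
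$$(u_\sigma)_\sigma:A\longrightarrow\prod_\sigma A^\sigma=(\operatorname{Res}_{L/L_0}A)_{\overline{\mathbb Q}}$$
is Galois-stable. It descends to an abelian variety $A'/L_0$, and the projection $A'_L\to A$ is an isogeny over $L$.

Under the resulting identification $V_\ell A'=V_\ell A$, for $\ell\neq p$, an element $\gamma$ acts by $v\mapsto u_\gamma^{-1}\gamma(v)$. The inertia group of $L_0$ below $\mathfrak p$ lies in $\operatorname{Gal}(C/\hat L_0)$. For $\gamma$ in this inertia group, $\gamma(v)$ and $v$ have the same reduction, and $u_\gamma$ reduces to the identity. So inertia acts trivially, and $A'$ has good reduction by the Néron–Ogg–Shafarevich criterion. ∎

### Corollary 3

Write $(E,\omega)$ as $y^2=4x^3-g_2x-g_3$ with $\omega=dx/y$, and put $\eta=x\,dx/y$. By Katz's description, the unit-root line is spanned by $\eta-\frac1{12}E_2(E,\omega)\,\omega$; see [Ka1] or [SB, §2]. This is an eigenline of the Frobenius endomorphism $\phi$ of a model of $E_0$ over a finite field. Its eigenvalue $\alpha$ is algebraic.

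Since $E_0$ is ordinary, $\phi\notin\mathbb Z$. Since $\operatorname{End}E=\mathbb Z$, the graph of $\phi$ generates $E^2$. If the eigenline contained a nonzero class $\zeta$ over $\overline{\mathbb Q}$, then $(-\alpha\zeta,\zeta)$ would restrict to zero on the graph. This contradicts Theorem A. ∎

### Corollary 4

Let $a=\dim A$. Since $A_0$ is supersingular, $\operatorname{End}(A_0)\otimes\overline{\mathbb Q}\simeq M_{2a}(\overline{\mathbb Q})$. This algebra does not preserve the Hodge filtration, so some endomorphism does not lift. Corollary 1 gives $\operatorname{trdeg}\mathcal P(A)\ge1$.

Let $B\subset A_0$ be an elliptic curve, and let $\phi_1,\dots,\phi_m$ be a basis of $\operatorname{End}(A_0)$. Put $f=(\phi_j|_B)_j:B\to A_0^m$ and $A'=(A^m)_f$. Since $B$ is the image of an endomorphism of $A_0$, the subspace $f_*\mathbb D(B)\subset H(A')\otimes C$ is defined over $\mathcal P(A)$.

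Composition with $f$ maps $\operatorname{Hom}^0(A',A)$ onto $\operatorname{Hom}^0(B,A_0)$, which has dimension $4a$. In characteristic zero a simple abelian variety $S$ satisfies $\dim\operatorname{End}^0S\le2\dim S$. Decomposing into simple factors, we get
$$4a\le\dim\operatorname{Hom}^0(A',A)\le2a\dim A'.$$
The second inequality is strict unless $A$ and $A'$ are isogenous to powers of the same CM elliptic curve. Outside that case $\dim A'>2$, and Theorem B gives $\operatorname{trdeg}\mathcal P(A)\ge2$.

For the upper bounds we use André's p-adic Betti lattice [An, I.5.3]. There is a $\overline{\mathbb Q}$-structure $V$ on $H^1_{\rm cr}(A_0)$ such that $\operatorname{End}(A_0)\otimes\overline{\mathbb Q}$ acts as $\operatorname{End}(V)$.

Suppose that $A$ has CM, and choose a polarization inducing complex conjugation on the CM algebra. It gives a symplectic form on $H^1_{\rm dR}(A/\overline{\mathbb Q})$. Adjunction for this form is the Rosati involution, so it preserves $\operatorname{End}(V)$. After scaling $V$, the form is therefore $\overline{\mathbb Q}$-valued on $V$ as well.

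The eigenlines of the CM algebra are rational for both structures. So a de Rham eigenbasis can be written $\omega_\chi=\Theta_\chi e_\chi$, with $e_\chi\in V$ and $\Theta_\chi\in C^\times$. The classes $\omega_\chi$ and $\omega_{\bar\chi}$ pair nontrivially. Thus
$$\Theta_\chi\Theta_{\bar\chi}\in\overline{\mathbb Q}^\times,\qquad\mathcal P(A)\subset\overline{\mathbb Q}\big((\Theta_\chi)_\chi\big). \tag{9}$$
Hence $\operatorname{trdeg}\mathcal P(A)\le a$. Since $\mathcal P$ is an isogeny invariant and $\mathcal P(E^n)=\mathcal P(E)$, this completes the proof. ∎

This also shows that the strict inequality in Theorem B is necessary. Take $A=E^2$, with $E$ a CM curve of supersingular reduction, and let $B$ be the graph of an endomorphism that does not lift up to isogeny. Then $B$ generates $A$, but $\mathbb D(B)$ is defined over $\mathcal P(E)$, which has transcendence degree $1$.

### Corollary 5

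Let $J_d$ be the Jacobian of the Fermat curve $x^d+y^d=1$, with $p\nmid d$. Under the action of $\mu_d\times\mu_d$, its de Rham cohomology is a sum of distinct eigenlines $\overline{\mathbb Q}\,\omega_\chi$. They are indexed by $\chi=(r,s)\in(\frac1d\mathbb Z/\mathbb Z)^2$ with $r,s,r+s\ne0$. The class $\omega_\chi$ is holomorphic exactly when $\langle r\rangle+\langle s\rangle<1$.

Modulo $\mathbb Q^\times$, the number $B_p(r,s)$ depends only on $\chi$. By Coleman's formula [Co, Proposition 1.4 and Theorem 1.7], the Frobenius endomorphism $\phi$ of the reduction over $\mathbb F_p$ satisfies
$$\phi^*\omega_\chi\in\overline{\mathbb Q}^\times\cdot B_p(p\chi)^{-1}\,\omega_{p\chi}. \tag{10}$$

**(1).** Write $(r,s)=p\chi$, and suppose that $B_p(r,s)$ is algebraic. By (10) and Proposition 6.1, some element of $\mathcal R=\operatorname{End}(J_d)\otimes\overline{\mathbb Q}$ maps $\omega_\chi$ to $\omega_{p\chi}$. So $\varepsilon_\chi\mathcal R\,\varepsilon_{p\chi}\ne0$, where $\varepsilon_\chi\in\mathcal R$ is the idempotent attached to $\chi$.

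Let $\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)$ act on the coefficients of $\mathcal R$. This gives $\varepsilon_{u\chi}\mathcal R\,\varepsilon_{up\chi}\ne0$ for every $u\in(\mathbb Z/d)^\times$. The algebra $\mathcal R$ acts faithfully on $H^1_{\rm dR}$ and preserves the Hodge filtration. So $\omega_{up\chi}$ is holomorphic whenever $\omega_{u\chi}$ is. This says that $p\,\Xi\subset\Xi$, and hence $p\,\Xi=\Xi$.

**(2).** Apply (1) with $r=s=1/3$ and with $r=s=1/4$. In both cases $\Xi=\{1\}$. The reflection formula $\Gamma_p(x)\Gamma_p(1-x)=\pm1$ shows that the two beta values equal $\Gamma_p(1/3)^3$ and $\Gamma_p(1/4)^2$ up to roots of unity.

**(3) and (4).** Take $A=J_3\times J_4$ and $d=12$ for (3). Take $A=J_5$ and $d=5$ for (4). In both cases $p^j\equiv-1\pmod d$ for some $j$. The reductions of these Fermat curves are then quotients of the Hermitian curve of degree $p^j+1$, so $A_0$ is supersingular.

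In neither case is $A$ isogenous to a power of an elliptic curve. The variety $J_3\times J_4$ has elliptic factors with different CM fields, and $J_5$ has the simple Jacobian of $y^2=x^5-1$ as a factor. Corollary 4 gives $\operatorname{trdeg}\mathcal P(A)\ge2$.

Since $\phi$ preserves $V$, formula (10) gives $\Theta_{p\chi}/\Theta_\chi\in\overline{\mathbb Q}^\times B_p(p\chi)$. Combining this with (9) and $p^j\chi=\bar\chi$, we obtain
$$\Theta_\chi^{-2}\in\overline{\mathbb Q}^\times\prod_{i=1}^jB_p(p^i\chi).$$
By (9) and the reflection formula, every element of $\mathcal P(A)$ is therefore algebraic over $\mathbb Q(\Gamma_p(1/3),\Gamma_p(1/4))$ in case (3), and over $\mathbb Q(\Gamma_p(1/5),\Gamma_p(2/5))$ in case (4). Each of these fields thus has transcendence degree $2$. ∎
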